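\documentclass{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,mathtools,lmodern}
\usepackage[hidelinks]{hyperref}

\newtheorem{ut}{Theorem}
\numberwithin{ut}{section}
\numberwithin{equation}{section}
\newtheorem{ul}[ut]{Lemma}
\newtheorem{uc}[ut]{Corollary}
\newtheorem{ucl}[ut]{Claim}
\theoremstyle{definition}
\newtheorem{ur}[ut]{Remark}

\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\newcommand{\HH}{\mathbb H}
\newcommand{\s}{\underline s}

\begin{document}

\title{Classifying the escaping dynamics of entire functions of finite order}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that all disjoint-type entire functions of finite order are topologically conjugate on their Julia sets. It follows that every transcendental entire function of finite order with bounded singular set is conjugate to $\exp(z)-1$ near infinity, and on the whole escaping set if it is hyperbolic. In particular, all of these hyperbolic functions have the same space of escaping endpoints. We also find a complete invariant for conjugacy by homeomorphisms of the plane, and show that it takes continuum many values.
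\end{abstract}

\maketitle

\section{Introduction}

Let $\mathcal B$ be the class of transcendental entire functions $f$ whose set of singular values $S(f)$ is bounded. For these functions the Julia set $J(f)$ is the closure of the escaping set $I(f)=\{z\in\mathbb C:f^n(z)\to\infty\}$ \cite{el}. A function $f\in\mathcal B$ is of \textit{disjoint type} if some bounded Jordan domain $D$ satisfies $S(f)\subset D$ and $f[\overline D]\subset D$. Examples are $f_a(z)=e^z+a$ with $a<-1$, and $z\mapsto f(\lambda z)$ for any $f\in\mathcal B$ and all small $\lambda\ne0$. We write $\mathcal B_1$ for the functions of finite order in $\mathcal B$, and $\mathcal B_p$ for the compositions of $p$ members of $\mathcal B_1$.

In 1993 Aarts and Oversteegen showed that the Julia sets of certain exponential and sine maps are copies of one plane set, now called the Cantor bouquet \cite{ao}. Bara\'nski \cite{bar} and Rottenfusser, R\"uckert, Rempe and Schleicher \cite{rrrs} proved that the Julia set of every disjoint-type function of finite order consists of arcs to $\infty$, called \textit{hairs}. Bara\'nski, Jarque and Rempe then showed that it is a Cantor bouquet \cite{bjr}. So all of these Julia sets are homeomorphic. But the homeomorphisms obtained in this way need not respect the dynamics, or even take escaping points to escaping points.

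The dynamics has been classified one parameter space at a time. Rempe gave an explicit model for exponential maps in 2006 \cite{rem1}. In 2009 he proved an analogue of B\"ottcher's theorem: two functions in $\mathcal B$ are conjugate near infinity provided they are quasiconformally equivalent \cite{rem2}. Pardo-Sim\'on built a separate model for cosine maps, and noted that it admits no order-preserving identification with the exponential one \cite{ps}. Working in the exponential model, Lipham proved that the escaping endpoints of $f_{-1}$ form a space which is not homeomorphic to Erd\H{o}s space $\mathfrak E=\ell^2\cap\mathbb Q^\omega$, and he suggested that this space is a basic object in its own right \cite{lip}.

Our main result is that in finite order there is only one dynamical system. It does not depend on the order, on the singular values, or on the number and shape of the tracts.

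\begin{ut}\label{t1}
Any two disjoint-type entire functions of finite order are topologically conjugate on their Julia sets. More generally, disjoint-type functions $f\in\mathcal B_p$ and $g\in\mathcal B_q$ are topologically conjugate on their Julia sets if and only if $p=q$.
\end{ut}

For instance $e^z-2$ and $\frac12\sin z$ are conjugate on their Julia sets, although the first Julia set has area zero and the second has positive area \cite{mcm}. Combining Theorem \ref{t1} with \cite{rem2,ars} gives a B\"ottcher theorem with a single normal form. The terms in it are defined in Section 2.2.

\begin{uc}\label{c2}
Every $f\in\mathcal B_p$ is conjugate near infinity to the iterate $f_{-1}^p$. If $f$ is hyperbolic, or more generally strongly geometrically finite, then $f\restriction I(f)$ is conjugate to $f^p_{-1}\restriction I(f_{-1})$.
\end{uc}

Let $\dot E(f)$ be the set of \textit{escaping endpoints}, that is, the points of $I(f)$ which are not interior points of any arc in $I(f)$.

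\begin{uc}\label{c3}
If $f\in\mathcal B_p$ is strongly geometrically finite, then $\dot E(f)\simeq\dot E(f_{-1})$. In particular $\dot E(f)\not\simeq\mathfrak E$.
\end{uc}

This applies for example to $\sin z$, and to $\pi\sinh z$, whose Julia set is $\mathbb C$.

The idea behind Theorem \ref{t1} is to match the inverse branches of two functions by their size instead of their position. The resulting conjugacy usually rearranges the hairs, and we determine exactly when this can be avoided. Call $f$ and $g$ \textit{ambiently conjugate} if some orientation-preserving homeomorphism of $\mathbb C$ restricts to a conjugacy between $f\restriction J(f)$ and $g\restriction J(g)$.

Let $f\in\mathcal B_1$ be of disjoint type, with $D$ as above. The components of $f^{-1}[\mathbb C\setminus\overline D]$ are the \textit{tracts} of $f$. There are finitely many by the Denjoy--Carleman--Ahlfors theorem. Number them $V_1,\dots,V_d$ in counterclockwise order at $\infty$. Fix $w\notin\overline D$, and list the solutions of $f(z)=w$ in $V_k$ as $z_{k,m}(f)$, $m\in\mathbb Z$, so that $z_{k,m}$ moves to $z_{k,m+1}$ when $w$ makes one counterclockwise turn around $\overline D$. Finally, let $A$ be the generalized logarithm of \cite{co}:
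$$A(t)=t\quad(0\le t\le1),\qquad A(t)=1+A(\log t)\quad(t\ge1).$$

\begin{ut}\label{t4}
Disjoint-type functions $f,g\in\mathcal B_1$ are ambiently conjugate if and only if they have the same number of tracts and, after a cyclic renumbering of the tracts of $g$,
\begin{equation}\label{inv}
\lim_{|m|\to\infty}\big(A(|z_{k,m}(f)|)-A(|z_{k,m}(g)|)\big)=0\quad\text{for every }k.
\end{equation}
\end{ut}

Thus $\frac12\sin z$ and $\frac14\exp(z^2)$ are ambiently conjugate. One might expect the number of tracts to be the only invariant, as the degree is for polynomials near $\infty$. This is false.

\begin{ut}\label{t5}
There are continuum many disjoint-type entire functions of finite order with one tract, no two of which are ambiently conjugate.
\end{ut}

\section{Preliminaries}

\subsection{Outline of paper}
In this section we state the results to be quoted, define a brush model $X$, and describe $J(f)$ by inverse branches. Section 3 shows that these branches, once sorted by size, stay a bounded hyperbolic distance from the branches of the model. The shadowing lemma of Section 4 turns that estimate into a conjugacy. Theorem \ref{t1} and its corollaries are proved in Section 5. In Section 6 we find all permutations of symbols which are induced by self-conjugacies of $X$. Theorems \ref{t4} and \ref{t5} are proved in Section 7.

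A \textit{conjugacy} is always a homeomorphism. The letters $c,C$ stand for positive constants which may depend on the functions under discussion and may change from line to line. We write $a\asymp b$ if $cb\le a\le Cb$.

\subsection{Known results}
Two functions in $\mathcal B$ are \textit{conjugate near infinity} if they are conjugate on closed forward-invariant subsets of $\mathbb C$ which contain, for some $R$, all of their respective orbits that stay in $\{|z|\ge R\}$. The Julia set is such a subset. This is an equivalence relation, because homeomorphisms between closed subsets of $\mathbb C$ are proper.

A function $f$ is \textit{strongly geometrically finite} if $S(f)$ meets the Fatou set in a compact set, the postsingular set meets $J(f)$ in a finite set, $J(f)$ contains no asymptotic value, and the local degree of $f$ is bounded on $J(f)$. Hyperbolic functions and $f_{-1}$ have this property.

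We use the following four results.
\begin{itemize}
\item[(A)] Let $f\in\mathcal B$ and $g(z)=\mu f(\lambda z)$ with $\lambda\mu\neq0$. Then $f$ and $g$ are conjugate near infinity. If both are of disjoint type, they are conjugate on their Julia sets \cite[Theorems 1.1, 3.1 and 3.2]{rem2}.
\item[(B)] If $f$ is strongly geometrically finite and $g(z)=f(\lambda z)$ is of disjoint type, then $f$ and $g$ are conjugate on their escaping sets. For $f=f_{-1}$ they are conjugate on their Julia sets \cite[Corollary 1.4 and Theorem 1.7]{ars}. Earlier cases are in \cite{rem2,mb}.
\item[(C)] The Julia set of a disjoint-type $f\in\mathcal B_1$ is a Cantor bouquet \cite{bjr}. A homeomorphism between Cantor bouquets which preserves the cyclic order of the hairs at $\infty$ extends to an orientation-preserving homeomorphism of $\mathbb C$ \cite[Theorem 2.8]{ar}.
\item[(D)] Let $U\subset\{|z|>1\}$ be a simply connected domain with connected boundary. Let $\tau$ map $U$ conformally onto the right half-plane, with $\tau(z)\to\infty$ exactly when $z\to\infty$. Then there are $f\in\mathcal B$ and a quasiconformal $\varphi:\mathbb C\to\mathbb C$ such that $f\circ\varphi=e^\tau$ where $\re\tau>2$, $|f\circ\varphi|\le e^2$ in the rest of $\mathbb C$, and $S(f)\subset\{|z|\le e^2\}$ \cite[Theorem 1.1]{bis}.
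\end{itemize}

\subsection{Orbit spaces and the brush model}
A \textit{system} on a metric space $Y$ is a family $L=(L_j)_{j\in\mathcal A}$ of continuous maps $Y\to Y$, indexed by a countable discrete alphabet $\mathcal A$. It is \textit{contracting} if $Y$ is complete and the maps have a common Lipschitz constant $\kappa<1$. Its \textit{orbit space} is
$$\Omega(L)=\{\langle y_n,s_n\rangle_{n<\omega}\in(Y\times\mathcal A)^\omega:y_n=L_{s_n}(y_{n+1})\text{ for all }n\},$$
with the product topology and the shift map $\sigma$. The sequence $\s=s_0s_1s_2\ldots$ is the \textit{address} of the orbit.

Let $\HH=\{\re\zeta>0\}$, and let $\rho$ be the hyperbolic distance given by $|d\zeta|/\re\zeta$. So $\rho(t,t')=|\log(t/t')|$ for $t,t'>0$. Put $\mathbb N_2=\{2,3,\dots\}$ and
$$\Lambda_j(t)=\log(t+j)\qquad(t\ge1,\ j\in\mathbb N_2).$$
Since $t\Lambda_j'(t)/\Lambda_j(t)\le1/\log3$, this is a contracting system on $([1,\infty),\rho)$. Our model is
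$$X=\Omega(\Lambda).$$
It is a uniformly expanding variant of the model in \cite{rem1}. A point $\langle t_n,s_n\rangle_{n<\omega}$ of $X$ is determined by $t_0$ and $\s$, because $t_{n+1}=e^{t_n}-s_n$. For each address which occurs, the possible values of $t_0$ form a closed half-line. These half-lines are the components of $X$. The sets $X_M=\{x\in X:t_0\le M\}$ are compact, since $t_n\le\exp^n(M)$ and $s_n\le\exp^{n+1}(M)$ on $X_M$.

\subsection{Inverse branches of $f$}
Let $f\in\mathcal B_1$ be of disjoint type, and put $W=\mathbb C\setminus\overline D$. We recall some standard facts \cite[Section 2]{rem2}. Each tract $V_k$ is an unbounded Jordan domain with $\overline{V_k}\subset W$, the map $f:V_k\to W$ is a universal covering, and $J(f)$ is the set of points whose orbits stay in $W$.

Let $\psi:\{|z|>1\}\to W$ be conformal with $\psi(\infty)=\infty$, and put $\Pi(\zeta)=\psi(e^\zeta)$. Then $\Pi:\HH\to W$ is a universal covering, and $\log^+|\Pi(\zeta)|=\re\zeta+O(1)$. For each $k$ choose a component $T_k$ of $\Pi^{-1}[V_k]$, and let $T=T_1\cup\dots\cup T_d$. Then $\Pi$ maps $T$ homeomorphically onto $f^{-1}[W]$. Since $\overline{V_k}\subset W$, there is $\varepsilon\in(0,1)$ with $\re\zeta>\varepsilon$ on $T$. The inverse of $\Pi\restriction T_k$ extends continuously to $\overline{V_k}$, so $T\cap\{\re\zeta\le x\}$ is bounded for every $x$.

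There are conformal isomorphisms $\phi_k:\HH\to T_k$ with $f\circ\Pi\circ\phi_k=\Pi$. Define a system on $\HH$ by
$$\mathcal A=\{1,\dots,d\}\times\mathbb Z,\qquad L_{(k,m)}(\zeta)=\phi_k(\zeta+2\pi im).$$
If $\langle\zeta_n,s_n\rangle_{n<\omega}\in\Omega(L)$, then $f(\Pi(\zeta_n))=\Pi(\zeta_{n+1})$, so $\Pi(\zeta_0)\in J(f)$. Conversely, each $z\in J(f)$ arises from exactly one orbit. Namely, $\zeta_n$ is the lift of $f^n(z)$ to $T$, and $s_n=(k,m)$ where $\zeta_n\in T_k$ and $2\pi im=\phi_k^{-1}(\zeta_n)-\zeta_{n+1}$. These coordinates depend continuously on $z$. We may therefore identify $f\restriction J(f)$ with the shift on $\Omega(L)$, and speak of the address of a point of $J(f)$.

\section{Lemmas for the inverse branches}

We keep the notation of Section 2.4. The estimates in the first lemma are familiar from \cite{el,bar,rrrs}. We prove them in the form needed here.

\begin{ul}[Geometry of tracts]\label{geo}
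There are $\kappa<1$ and $c,C>0$ such that for all $k$ and all $\zeta,\zeta'\in\HH$:
\begin{enumerate}
\item $|\phi_k(\zeta)-\phi_k(\zeta')|\le2\pi\rho(\zeta,\zeta')$,
\item $\rho(\phi_k(\zeta),\phi_k(\zeta'))\le\kappa\rho(\zeta,\zeta')$,
\item $\re\phi_k(\zeta)\ge c(1+\log^+\re\zeta)$, and
\item $|\im\phi_k(\zeta)|\le C\re\phi_k(\zeta)$.
\end{enumerate}
\end{ul}

\begin{proof}
The domain $T_k$ is disjoint from $T_k+2\pi i$, so it contains no disc of radius greater than $\pi$. By Koebe's theorem its hyperbolic density is at least $1/(2\pi)$. This gives (1). At a point with real part $x$ the density is also at least $1/(x-\varepsilon)$. Its ratio to the density of $\HH$ is therefore at least
$$\max\Big\{\frac x{2\pi},\frac x{x-\varepsilon}\Big\}\ge1+\frac\varepsilon{2\pi},$$
which gives (2). If $\xi=\phi_k(\zeta)$, then finite order implies
$$\re\zeta\le\log^+|f(\Pi(\xi))|+C\le e^{C(1+\re\xi)}.$$
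Since $\re\xi>\varepsilon$, we get (3).

For (4), let $\Gamma$ be the curve $\{\phi_k(t):t\ge1\}$ together with the horizontal segment from $\phi_k(1)$ to the imaginary axis. By (1) and (3), $\Gamma$ tends to $\infty$ inside a region $Q=\{|\im\xi|\le C(1+\re\xi)\}$. Let $N$ be a large integer. Then $\Gamma+2\pi iN$ misses $T_k$, because the curve lies in a translate of $T_k$ and the segment lies above the bounded set $T_k\cap\{\re\xi\le\re\phi_k(1)\}$. It also misses the vertical half-line below $\phi_k(1)$. Now $\Gamma+2\pi iN$ separates the part of $\HH$ above $Q+2\pi iN$ from the part below. So no point of $T_k$ lies above $Q+2\pi iN$. Similarly no point of $T_k$ lies below $Q-2\pi iN$. Since $\re\xi>\varepsilon$ on $T_k$, (4) follows.
\end{proof}

Define the \textit{size} of a symbol $j\in\mathcal A$ to be $b_j=\re L_j(1)$.

\begin{ul}[Sorting by size]\label{sort}
There is a bijection $\nu:\mathcal A\to\mathbb N_2$ such that $b_j\asymp\log\nu(j)$.
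\end{ul}

\begin{proof}
The points $\Pi(L_j(1))$ are distinct zeros of $f-\Pi(1)$, and $|\Pi(L_j(1))|\le Ce^{b_j}$. By finite order and Jensen's formula, at most $e^{Cx}$ symbols have size $\le x$, for every $x\ge\varepsilon$. So we can list $\mathcal A$ as $j_2,j_3,\dots$ in order of non-decreasing size. Then $n-1\le\exp(Cb_{j_n})$. Since $b_{j_n}>\varepsilon$, this gives $\log n\le Cb_{j_n}$.

On the other hand, Lemma \ref{geo}(1) shows that
$$b_{(1,m)}\le b_{(1,0)}+2\pi\rho(1,1+2\pi im)\le C\log(|m|+2).$$
Taking $m=0,\dots,n-2$ we find $n-1$ symbols of size at most $C\log n$. Hence $b_{j_n}\le C\log n$. Put $\nu(j_n)=n$.
\end{proof}

The size of $(k,m)$ can be far smaller than $\log|m|$, as we will see in Section 7. So the sorting cannot be skipped.

\begin{ul}[Comparison with the model]\label{comp}
There is $C$ such that
$$\rho\big(L_j(\zeta),\Lambda_{\nu(j)}(t)\big)\le\rho(\zeta,t)+C$$
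for all $j\in\mathcal A$, $\zeta\in\HH$ and $t\ge1$.
\end{ul}

\begin{proof}
By Lemma \ref{geo}(2) we may assume $\zeta=t$. Let $x=\re L_j(t)$. Parts (1) and (3) of that lemma give $|x-b_j|\le2\pi\log t$ and $\log t\le Cx$. Therefore
$$x\asymp b_j+\log t\asymp\log\nu(j)+\log t\asymp\log(t+\nu(j)).$$
This says that $\rho(x,\Lambda_{\nu(j)}(t))\le C$. And $\rho(L_j(t),x)\le C$ by part (4).
\end{proof}

\section{Shadowing lemma}

A \textit{sector} will mean a set
$$\Sigma=\{\zeta:\re\zeta\ge\varepsilon\text{ and }|\im\zeta|\le C\re\zeta\},\qquad0<\varepsilon<1,$$
with the metric $\rho$. By Lemma \ref{geo}, $T$ is contained in a sector. On any such sector $L$ is a contracting system, with the same orbit space as on $\HH$. The next lemma is the usual shadowing argument for expanding maps, as used in \cite{rem1,rem2}.

\begin{ul}\label{shad}
Let $L$ be a contracting system on a sector $\Sigma$, and let $L'$ be a contracting system on $([1,\infty),\rho)$ with the same alphabet. If $\rho(L_j(t),L'_j(t))$ is bounded over all $j$ and all $t\ge1$, then there is an address-preserving conjugacy $\Omega(L)\to\Omega(L')$.
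\end{ul}

\begin{proof}
Let $K$ be either system. Call $\langle y_n,s_n\rangle_{n<\omega}$ a \textit{$C$-pseudo-orbit} of $K$ if $\rho(y_n,K_{s_n}(y_{n+1}))\le C$ for all $n$. Given one, put
$$y_n^N=K_{s_n}\circ\dots\circ K_{s_{N-1}}(y_N)\qquad(N\ge n).$$
Then $\rho(y_n^N,y_n^{N+1})\le C\kappa^{N-n}$. So the limits $y_n^*=\lim_Ny_n^N$ exist and form an orbit with address $\s$, and $\rho(y_n,y_n^*)\le C/(1-\kappa)$. The convergence is uniform over all $C$-pseudo-orbits, so $y_n^*$ depends continuously on the pseudo-orbit. By contraction, two orbits with the same address which stay a bounded distance apart are equal.

The continuous map $h(\zeta)=\max\{1,\re\zeta\}$ moves the points of $\Sigma$ a bounded distance. So there is one constant $C$ such that $h$ takes every orbit of $L$ to a $C$-pseudo-orbit of $L'$, and every orbit of $L'$ is a $C$-pseudo-orbit of $L$. We obtain continuous maps $\Omega(L)\to\Omega(L')$ and $\Omega(L')\to\Omega(L)$. Each sends an orbit to the unique orbit of the other system which has the same address and stays a bounded distance from it. By uniqueness the two maps are mutually inverse and commute with $\sigma$.
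\end{proof}

\section{Proof of Theorem \ref{t1}}

The theorem follows from two claims.

\begin{ucl}\label{cl1}
If $f\in\mathcal B_p$ is of disjoint type, then $f\restriction J(f)$ is conjugate to $\sigma^p\restriction X$.
\end{ucl}

\begin{proof}
Suppose first that $p=1$. By Lemma \ref{comp} we can apply Lemma \ref{shad} with $L'_j=\Lambda_{\nu(j)}$. This gives a conjugacy
\begin{equation}\label{theta}
\theta_f:J(f)\to X
\end{equation}
which takes points of address $s_0s_1\ldots$ to points of address $\nu(s_0)\nu(s_1)\ldots$.

Now let $f=h_p\circ\dots\circ h_1$ with $h_i\in\mathcal B_1$. Put $R_0=1$. Choose $R_1,\dots,R_p$ in turn so that the disc $\{|z|<R_i\}$ contains $S(h_i)$ and the $h_i$-image of $\{|z|\le R_{i-1}\}$. The functions $g_i(z)=h_i(R_{i-1}z)/R_i$ are of disjoint type with $D$ the unit disc, and so is
$$g=g_p\circ\dots\circ g_1=f/R_p.$$
By (A) it is enough to prove the claim for $g$.

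Let $L^i$ be the system of $g_i$, formed with $\Pi=\exp$ and re-indexed by $\mathbb N_2$ using Lemma \ref{sort}. All $p$ systems are contracting on one sufficiently large sector. A point lies in $J(g)$ exactly when it stays outside $\overline D$ as $g_1,\dots,g_p,g_1,\dots$ are applied in turn. Lifting these successive images as in Section 2.4 identifies $g\restriction J(g)$ with the shift on the orbit space of the system
$$L^1_{j_1}\circ\dots\circ L^p_{j_p},\qquad(j_1,\dots,j_p)\in\mathbb N_2^p.$$
By $p$ applications of Lemma \ref{comp}, these maps are at uniformly bounded distance from $\Lambda_{j_1}\circ\dots\circ\Lambda_{j_p}$ on $[1,\infty)$. The shift on the orbit space of the latter system is $\sigma^p\restriction X$. Apply Lemma \ref{shad}.
\end{proof}

\begin{ucl}
If $\sigma^p\restriction X$ and $\sigma^q\restriction X$ are conjugate, then $p=q$.
\end{ucl}

\begin{proof}
Let $N(M,n)$ be the number of fixed points of $\sigma^n$ in $X_M$. By the contraction principle, each word $s_0\ldots s_{n-1}$ begins the address of exactly one fixed point of $\sigma^n$. So for fixed $M\geq1$ and large $n$,
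$$N(M,n)\le(\exp^n(M))^n\le\exp^{n+1}(M).$$
Next let $2\le j\le\exp^n(1)$. Then $\Lambda_j(3)\le\exp^{n-1}(1)+2$. Also $\Lambda_2(t+2)\le\log t+2$ for $t\ge1$. Hence $\Lambda_2^{n-1}\circ\Lambda_j$ maps $[1,3]$ into itself, and so $N(3,n)\ge\exp^n(1)-2$.

A conjugacy from $\sigma^p$ to $\sigma^q$ takes the compact set $X_3$ into some $X_M$. Thus $\exp^{pn}(1)-2\le\exp^{qn+1}(M)$ for all large $n$. This forces $p\le q$, and by symmetry $p=q$.
\end{proof}

This completes the proof of Theorem \ref{t1}.\hfill$\blacksquare$

\subsection*{Proof of Corollaries \ref{c2} and \ref{c3}}
By (B) and Claim \ref{cl1}, $f_{-1}\restriction J(f_{-1})$ is conjugate to $\sigma\restriction X$. Let $f\in\mathcal B_p$, and choose $\lambda$ so that $g(z)=f(\lambda z)$ is of disjoint type. Claim \ref{cl1} shows that $g\restriction J(g)$ is conjugate to $f_{-1}^p\restriction J(f_{-1})$. A point of a Julia set escapes exactly when its orbit eventually leaves every compact subset of that Julia set for good. So the conjugacy takes $I(g)$ onto $I(f^p_{-1})=I(f_{-1})$. Corollary \ref{c2} now follows from (A) and (B).

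The set $\dot E(f)$ is defined by the topology of $I(f)$, so $\dot E(f)\simeq\dot E(f_{-1})$ when $f$ is strongly geometrically finite. The latter space is not homeomorphic to $\mathfrak E$ by \cite[Corollary 1.2]{lip}.\hfill$\blacksquare$

\begin{ur}
The construction of $\theta_f$ uses none of (A)--(D), and it does not assume that $J(f)$ contains any arc. So it also gives a new proof of the existence of hairs in finite order \cite{bar,rrrs}. Some restriction on growth is necessary, since there is a disjoint-type function whose Julia set contains no arc \cite{rrrs}.
\end{ur}

\section{Relabeling lemma}

The function $A$ is an increasing homeomorphism of $[0,\infty)$. It satisfies $A(e^t)=A(t)+1$ and $A'(t)\le\min\{1,1/t\}$. For large $r$ we have $A(r)=2+A(\log\log r)$, and hence
\begin{equation}\label{flat}
A(r)-A(r')\to0\quad\text{if }r\to\infty\text{ and }\log r\asymp\log r'.
\end{equation}

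Say that a permutation $\beta$ of $\mathbb N_2$ is \textit{realized} if some conjugacy of $\sigma\restriction X$ with itself takes points of address $s_0s_1\ldots$ to points of address $\beta(s_0)\beta(s_1)\ldots$.

\begin{ul}\label{relab}
A permutation $\beta$ of $\mathbb N_2$ is realized if and only if $A(\beta(j))-A(j)\to0$ as $j\to\infty$.
\end{ul}

To prove this we pass to a piecewise linear model. For any permutation $\beta$ put $a_j=A(\beta(j))$, and note that $a_j>1$. Let $Y_\beta$ be the orbit space of the system
$$v\mapsto\max\{v,a_j\}-1\qquad(v\ge0,\ j\in\mathbb N_2).$$

\begin{ucl}\label{trop}
If $a_j-A(j)\to0$, then there is an address-preserving conjugacy $\Phi:X\to Y_\beta$.
\end{ucl}

\begin{proof}
Let $x=\langle t_n,s_n\rangle_{n<\omega}\in X$ and $u_n=A(t_n)$. We have $e^{t_n}/2\le\max\{t_{n+1},s_n\}\le e^{t_n}$. Applying $A$ gives
\begin{equation}\label{rec}
u_n=\max\{u_{n+1},A(s_n)\}-1+\epsilon_n,
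\end{equation}
where $0\le\epsilon_n\le A(t_n)-A(t_n-\log2)\le3/t_n$. So $u_n-n$ decreases to a limit $P(x)\in[-\infty,\infty)$, which plays the role of the potential in \cite{sz}. Clearly $P(\sigma x)=P(x)+1$. Define
$$v(x)=\max\Big\{P(x),\ \sup_{m<\omega}\,(a_{s_m}-1-m)\Big\},$$
and let $v^*(x)$ be the same expression with $A(s_m)$ in place of $a_{s_m}$. We first show that
\begin{equation}\label{close}
v(x)-u_0\text{ is bounded on $X$, and tends to $0$ uniformly as }t_0\to\infty.
\end{equation}

By \eqref{rec}, $v^*(x)\le u_0$. Let $N\le\infty$ be the first index with $s_N\ge t_{N+1}$. For $n<N$ we have $u_n=u_{n+1}-1+\epsilon_n$ and $t_{n+1}\ge e^{t_n}/2\ge(e/2)t_n$. Thus $u_0$ exceeds $A(s_N)-1-N$ (or $P(x)$, if $N=\infty$) by at most $\sum_n3(2/e)^n/t_0\le12/t_0$. This proves \eqref{close} for $v^*$. If $B=\sup_j|a_j-A(j)|$, then $|v-v^*|\le B$. Terms with $A(s_m)<v^*(x)-2B$ can be dropped from both suprema without changing $v(x)$ or $v^*(x)$. For the remaining terms, $a_{s_m}-A(s_m)\to0$ uniformly as $t_0\to\infty$. This proves \eqref{close}.

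Put $v_n=v(\sigma^nx)$. Then $v_n=\max\{v_{n+1},a_{s_n}\}-1$. So $\Phi(x)=\langle v_n,s_n\rangle_{n<\omega}$ defines a map $X\to Y_\beta$ which commutes with $\sigma$.

\textit{$\Phi$ is continuous and closed.} For $N\ge1$ let $c_N=\max_{m<N}(a_{s_m}-1-m)$. Then $c_N>0$ and $v(x)=\max\{c_N,v_N-N\}$. The continuous function $\max\{c_N,u_N-N\}$ equals $v(x)$ unless $u_N>N$ or $v_N>N$. In that case it differs from $v(x)$ by at most $|u_N-v_N|$, which is uniformly small for large $N$ by \eqref{close}. So $v$ is a uniform limit of continuous functions, and $\Phi$ is continuous. By \eqref{close} and compactness of the sets $X_M$, the map $\Phi$ is proper. Hence it is closed.

\textit{$\Phi$ is one-to-one.} Suppose $x$ and $x'$ have the same address and $t_0<t_0'$. The differences $\delta_n=t_n'-t_n$ satisfy $\delta_{n+1}=e^{t_n'}-e^{t_n}\ge e\delta_n$. Choose $N$ with $\delta_N\ge2$. For $n\ge N$,
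$$t'_{n+1}-1\ge\delta_{n+1}=e^{t_n'}(1-e^{-\delta_n})\ge e^{t_n'-1}.$$
So $A(t_n'-1)-n$ is non-decreasing from $N$ on, and
$$P(x')\ge A(t'_N-1)-N>A(t_N)-N\ge P(x).$$
Thus $u_n'\to\infty$ and $\liminf(u_n'-u_n)>0$. By \eqref{close} we cannot have $v_n=v_n'$ for all $n$.

\textit{$\Phi$ is onto.} It is enough to show that its image is dense. Let $\langle w_n,s_n\rangle_{n<\omega}\in Y_\beta$ and $N<\omega$. Let $l=\beta^{-1}(2)$, so that $a_l$ is the least of the $a_j$. The points of $X$ with address $s_0\ldots s_Nlll\ldots$ form a half-line, on which $v_N$ is continuous and unbounded above. One of them is mapped by $\sigma^{N+1}$ to the fixed point with address $lll\ldots$. There $P=-\infty$, and so $v_N=a_{s_N}-1\le w_N$. Hence $v_N=w_N$ at some point of the half-line. At that point $v_n=w_n$ for all $n\le N$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{relab}]
Renaming each symbol $j$ as $\beta(j)$ is a conjugacy $Y_\beta\to Y_{\mathrm{id}}$. If $A(\beta(j))-A(j)\to0$, then Claim \ref{trop} for $\beta$ and for the identity shows that $\beta$ is realized.

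Conversely, suppose $\beta$ is realized. By Claim \ref{trop} there is a self-conjugacy $\theta$ of $Y_{\mathrm{id}}$ which acts on addresses by $\beta$. The points of $Y_{\mathrm{id}}$ with a constant address $lll\ldots$ are the points $y_l(P)$, $P\in[-\infty,\infty)$, with coordinates
$$v_i=\max\{P+i,\ A(l)-1\}.$$
The map $y_l$ is an embedding, and $\sigma(y_l(P))=y_l(P+1)$. Let $l=\beta(2)$. Then $\theta(y_2(P))=y_l(h(P))$ for an increasing homeomorphism $h$ of $[-\infty,\infty)$ with $h(P+1)=h(P)+1$.

For $j\in\mathbb N_2$ let $n=n(j)=\lfloor A(j)\rfloor-1$. Let $x_j$ be the point whose address begins with $n$ twos followed by $j$, and which is mapped by $\sigma^{n+1}$ to the fixed point $y_2(-\infty)$. For large $j$ and $i\le n$, the $i$-th coordinates of $x_j$ and $\theta(x_j)$ are
$$\max\{A(j)-1-n+i,\ A(2)-1\}\quad\text{and}\quad\max\{A(\beta(j))-1-n+i,\ A(l)-1\}.$$
Suppose $A(j)-1-n(j)\to P\in[0,1]$ along a sequence $j\to\infty$. Then $x_j\to y_2(P)$, so $\theta(x_j)\to y_l(h(P))$. Looking at a coordinate $i$ with $h(P)+i>A(l)-1$, we see that $A(\beta(j))-1-n(j)\to h(P)$. By compactness of $[0,1]$ it follows that
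$$A(\beta(j))-h(A(j))\to0\quad\text{as }j\to\infty.$$

It remains to show that $h$ is the identity. Suppose $h(r)=r-2\delta$ with $r\in\mathbb R$ and $\delta>0$. For large $n$, $\beta$ maps the finite set $\{j:A(j)\le r+n\}$ into $\{j:A(j)\le r+n-\delta\}$. The second set is strictly smaller because $A(j+1)-A(j)\to0$. This contradicts injectivity of $\beta$. So $h(r)\ge r$ for all $r$. The same argument for $\theta^{-1}$ gives $h^{-1}(r)\ge r$.
\end{proof}

\section{Conjugacy in the plane}

\subsection*{Proof of Theorem \ref{t4}}
We have $z_{k,m}=\Pi(L_{(k,m)}(\zeta_k))$ for suitable $\zeta_k\in\Pi^{-1}(w)$. By Lemma \ref{geo}(1), $\log^+|z_{k,m}|=b_{(k,m)}+O(1)$. This holds for every choice of $w$, $T_k$ and $\phi_k$, and wherever the numbering by $m$ starts. So by Lemma \ref{sort} and \eqref{flat},
$$A(|z_{k,m}|)-A(\nu(k,m))\to0\quad\text{as }|m|\to\infty.$$
Suppose $f$ and $g$ have the same number of tracts, and so the same alphabet. Using the conjugacies \eqref{theta}, apply Lemma \ref{relab} to $\beta=\nu_g\circ\nu_f^{-1}$. We find:
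\begin{quote}
$(*)$\quad There is an address-preserving conjugacy $J(f)\to J(g)$ if and only if \eqref{inv} holds.
\end{quote}

We next recall how addresses determine the order of hairs; compare \cite{rrrs,bjr}. Disjoint arcs in $\HH$ whose real parts tend to $+\infty$ are ordered vertically. Choose the lifts of the tracts so that $T_1<\dots<T_d<T_1+2\pi i$ in this order. Then the vertical order of the lifts of hairs to $T$ induces the counterclockwise cyclic order of the hairs at $\infty$. If $\gamma_{\s}$ is the lifted hair with address $\s$, then $\gamma_{(k,m)\s}=\phi_k[\gamma_{\s}+2\pi im]$. Each $\phi_k$ preserves orientation and fixes $\infty$, so it preserves the vertical order. Hence the vertical order of lifted hairs is the lexicographic order of their addresses, where $\mathcal A$ is itself ordered lexicographically.

If \eqref{inv} holds, then the conjugacy in $(*)$ preserves the cyclic order of hairs. By (C), $f$ and $g$ are ambiently conjugate.

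Conversely, suppose $f$ and $g$ are ambiently conjugate. The conjugacy induces a bijection $\Theta$ between their sets of addresses, which commutes with $\sigma$ and preserves cyclic order. Fix an address $\underline r$ of $f$. Its preimages under $\sigma$ are the addresses $j\underline r$, $j\in\mathcal A$. For $\s\ne\s'$, the counterclockwise interval from $\s$ to $\s'$ contains only finitely many of these preimages if and only if the two hairs lie in the same tract and $\s<\s'$. The same is true for $g$ and $\Theta(\underline r)$. So $\Theta$ maps the hairs in each tract of $f$ increasingly onto the hairs in a tract of $g$. In particular the numbers of tracts agree. Renumber the tracts of $g$ cyclically, choosing their lifts as above, so that tract $k$ goes to tract $k$. Now $\Theta$ preserves lexicographic order.

An increasing bijection of $\mathbb Z$ is a translation. So there are integers $c_k(\s)$ with
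$$\Theta((k,m)\s)=(k,m+c_k(\s))\,\Theta(\s)\quad\text{for all }m.$$
If $\s<\s'$, then $(k,0)\s<(k,0)\s'<(k,1)\s$. Applying $\Theta$ and using $\Theta(\s)<\Theta(\s')$ gives $c_k(\s)\le c_k(\s')<c_k(\s)+1$. So $c_k$ is constant. Replace the map $\phi_k$ of $g$ with $\zeta\mapsto\phi_k(\zeta+2\pi ic_k)$. Then $\Theta$ preserves the first symbol of each address, and therefore all symbols. By $(*)$, \eqref{inv} holds.\hfill$\blacksquare$

\subsection*{Proof of Theorem \ref{t5}}
We construct tracts with long side channels which lead back toward the origin. Tracts that fold back were used in \cite{rrrs,pr} to destroy the bouquet structure. Here each side channel has the same width as the main channel, and this keeps the order finite.

Let $x_1=10$ and $x_{n+1}=e^{x_n}$. For $Z\subset\{1,2,\dots\}$ let $G\subset\mathbb R^2=\mathbb C$ be the union of
\begin{itemize}
\item the \textit{main channel} $(0,\infty)\times(0,\pi)$,
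\item the \textit{side channels} $(x_n,x_{n+1})\times(\pi,2\pi)$ for $n\in Z$, and
\item the \textit{gates} $(x_{n+1}-2,x_{n+1})\times\{\pi\}$ for $n\in Z$.
\end{itemize}
Then $G$ is a simply connected domain. Let $\tau:G\to\HH$ be conformal, with boundary values $\tau(\pi i/2)=0$ and $\tau(\infty)=\infty$. Put $u=\re\tau$, $q_x=x+\pi i/2$ and $p_n=x_n+1+3\pi i/2$.

\begin{ucl}\label{est}
For all sufficiently large $\xi\in G$ and $n\in Z$:
\begin{enumerate}
\item $\log|\tau(\xi)|\asymp\re\xi$ if $\xi$ is in the main channel,
\item $\log|\tau(\xi)|\asymp x_{n+1}$ if $\xi$ is in the $n$-th side channel or its gate,
\item $\log u(\xi)\le C\re\xi$, and
\item $u(p_n)\ge1$.
\end{enumerate}
\end{ucl}

\begin{proof}
Call $x\ge3$ \textit{regular} if it lies in none of the intervals $(x_{n+1}-3,x_{n+1}+1)$. For regular $x$, the crosscut $\chi_x=\{x\}\times(0,\pi)$ separates $\pi i/2$ from $\infty$ in $G$. Let $N(x)$ be the number of gates to its left, so that $N(x)=o(x)$. We show that for large regular $x$ and $\xi\in\chi_x$,
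\begin{equation}\label{cross}
x-N(x)-C\le\log|\tau(\xi)|\le\log u(q_x)+C\le2x+2C.
\end{equation}

The vertical crosscut of $G$ through $q_t$ has length $\ell(t)=\pi$, except over the gates, where $\ell(t)=2\pi$. Ahlfors' distortion theorem \cite[Chapter IV, \S4]{nev} gives $\log|\tau(\xi)|\ge\pi\int_1^xdt/\ell(t)-C$. This is the first inequality. For $t\ge1$ the unit disc about $q_t$ lies in $G$, so $|\tau'(q_t)|\le2u(q_t)$ by the Schwarz lemma. Integrating gives the third inequality. For the second, restrict $\tau$ to $(x-1,x+1)\times(0,\pi)$. Reflection across either horizontal side extends this restriction to a univalent map. By Koebe's distortion theorem, $|\tau'|\le C|\tau'(q_x)|$ on $\chi_x$. So $\tau[\chi_x]$ has diameter at most $Cu(q_x)$. Its ends lie on the imaginary axis on opposite sides of $0$, and \eqref{cross} follows.

We have $|\tau|\le\sup_{\chi_x}|\tau|$ on the bounded side of $\chi_x$, and $|\tau|\ge\inf_{\chi_x}|\tau|$ on the unbounded side. A large point $\xi$ of the main channel lies between two regular crosscuts $\chi_x$ with $|x-\re\xi|\le5$. The $n$-th side channel and its gate lie in the part of $G$ between $\chi_{x_{n+1}-3}$ and $\chi_{x_{n+1}+1}$. This proves (1) and (2).

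In a side channel we have $u(x+iy)\le u(x+i(2\pi-y))$ by the maximum principle. Indeed the two sides agree on the gate, and the left side vanishes on the rest of the boundary. So (3) follows from (1).

For (4), let $s=x_{n+1}-x_n$. After a translation, the exponential function maps the $n$-th side channel onto $\{1<|w|<e^s\}\cap\HH$. This set contains the disc with diameter $(1,e^s)$, in which $e$ and $e^{s-1}$ are at hyperbolic distance at most $s$. So the hyperbolic distance in $G$ from $p_n$ to $x_{n+1}-1+3\pi i/2$ is at most $s$. The latter point is joined through the gate to $q=q_{x_{n+1}-3}$ by a path of bounded hyperbolic length. Since $\log u$ is $1$-Lipschitz in the hyperbolic metric, \eqref{cross} gives
$$\log u(p_n)\ge\log u(q)-s-C\ge x_n-n-C.$$
This is positive for large $n$.
\end{proof}

Apply (D) to the domain $U=\{e^{\xi/2}:\xi\in G\}$ and the map $e^{\xi/2}\mapsto\tau(\xi)$, obtaining $f$ and $\varphi$. A quasiconformal map of $\mathbb C$ satisfies $\log|\varphi(z)|\asymp\log|z|$ for large $z$. So $f$ has finite order by Claim \ref{est}(3). Since $|f(\varphi(0))|\le e^2$, the function
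$$g_Z(z)=f(\varphi(0)+\lambda z)$$
is of disjoint type for small $\lambda>0$, with $D=\{|z|<e^3\}$. It has one tract. The solutions of $g_Z(z)=e^4$, in their natural order, are
$$z_m(g_Z)=\frac{\varphi(e^{\xi_m/2})-\varphi(0)}\lambda,\qquad\text{where }\xi_m=\tau^{-1}(4+2\pi im).$$
Thus $\log|z_m(g_Z)|\asymp\re\xi_m$ for large $|m|$.

For large $n\in Z$ choose $m_n\in\mathbb Z$ with $|2\pi m_n-\im\tau(p_n)|\le\pi$. By Claim \ref{est},
$$0\le\log u(p_n)\le Cx_n\quad\text{and}\quad\log|\tau(p_n)|\asymp x_{n+1}.$$
Hence $\log|m_n|\asymp x_{n+1}$ and $\rho(\tau(p_n),4+2\pi im_n)\le Cx_n$. The hyperbolic density of $G$ is bounded below, because $G$ lies in a strip. So $\re\xi_{m_n}\le Cx_n$, and by \eqref{flat}
\begin{equation}\label{low}
A(|z_{m_n}(g_Z)|)\le A(x_n)+1+o(1).
\end{equation}

Now let $Z'$ be another set such that $Z\setminus Z'$ is infinite, and let $\xi'_m$ be the corresponding points of its domain. Take a large $n\in Z\setminus Z'$. Since $\log|m_n|\asymp x_{n+1}$ and $x_{l+1}/x_l\to\infty$, Claim \ref{est}(2) for $Z'$ shows that $\xi'_{m_n}$ is in no side channel or gate of index $l\ne n$. There is none of index $n$. So $\xi'_{m_n}$ is in the main channel, and $\re\xi'_{m_n}\asymp x_{n+1}$ by Claim \ref{est}(1). Therefore
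$$A(|z_{m_n}(g_{Z'})|)=A(x_{n+1})+1+o(1)=A(x_n)+2+o(1).$$
Together with \eqref{low}, this shows that \eqref{inv} fails. By Theorem \ref{t4}, $g_Z$ and $g_{Z'}$ are not ambiently conjugate. To finish, let $Z$ range over a family of continuum many infinite sets with pairwise finite intersections.\hfill$\blacksquare$

\end{document}
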